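\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\av}{\natural}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Surface bundles without Einstein metrics]
{Surface bundles and Lefschetz fibrations \\ without Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a new obstruction to Einstein metrics in dimension four. If a closed Einstein $4$-manifold $X$ maps to a closed hyperbolic $3$-manifold $M$ non-trivially on third homology, then the volume of $M$ is bounded in terms of the Euler characteristic of $X$. As a consequence, for all $g,h\geq 2$, infinitely many genus $g$ surface bundles over a genus $h$ surface admit no Einstein metric. Stabilizations yield such bundles with non-zero signature, as well as Lefschetz fibrations.
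\end{abstract}

\maketitle

\section{Introduction}

The total space of a holomorphic genus $g$ bundle over a curve of genus $h$, with $g,h\geq 2$, has ample canonical class. By the theorem of Aubin and Yau, it carries an Einstein metric. A smooth bundle with these genera is always symplectic, but Baykur \cite{Bay} used fiber sums and section sums to build infinite families which are not complex, even with non-zero signature. One can then ask whether the Einstein metric survives when the complex structure is lost. We show that in general it does not, for any $g,h \geq 2$.

The classical obstructions to Einstein metrics compare the Euler characteristic with the signature (Hitchin and Thorpe, see \cite{Besse}), the simplicial volume (Gromov \cite{Gr}), the minimal entropy (Sambusetti \cite{Sam}), or Seiberg--Witten classes (LeBrun \cite{Le}). See \cite{Le2} for a recent survey. Aspherical manifolds with positive Euler characteristic and no Einstein metric have been built from hyperbolic pieces \cite{An2,DC}. To our knowledge, no surface bundle with $g,h\geq 2$ was known to lack an Einstein metric. Our basic examples carry metrics which are arbitrarily close to being Einstein, and even locally symmetric (Remark \ref{almost}), so a different kind of obstruction is needed.

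Here are our main results. All manifolds are smooth, connected and oriented, and $\eu$ denotes the Euler characteristic.

\begin{thm}\label{obstruction}
Let $X$ be a closed Einstein $4$-manifold, $M$ a closed hyperbolic $3$-manifold, and $f\colon X\to M$ a map which is non-zero on $H_3(\,\cdot\,;\Q)$. Then $\vol(M)$ is bounded above by a constant which depends only on $\eu(X)$.
\end{thm}

\begin{thm}\label{main}
In each of the following cases, and for fixed $g$ and $h$, there are infinitely many homotopy types of total spaces which contain no Einstein manifold:
\begin{itemize}
\item[(i)] genus $g$ surface bundles over $\Sigma_h$ with the signature and the homology groups of $\Sigma_g\times\Sigma_h$, for all $g,h\geq 2$;
\item[(ii)] genus $g$ surface bundles over $\Sigma_h$ with a fixed non-zero signature, for $g\geq 5$ and $h\geq 9$;
\item[(iii)] relatively minimal genus $g$ Lefschetz fibrations over $\Sigma_h$ with one critical point, for $g\geq 5$ and $h\geq 2$.
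\end{itemize}
\end{thm}

Theorem \ref{obstruction} can be viewed as a weak Riemannian counterpart of the Parshin--Arakelov finiteness theorem. Finiteness itself fails, since Anderson's Dehn fillings \cite{An} give infinitely many Einstein $4$-manifolds with the same Euler characteristic. The proof therefore has to control Einstein manifolds with large collapsed parts. We show that, up to a bounded error, the part which collapses to dimension three consists of products of a hyperbolic surface with a hyperbolic cusp, and that the surface moves a bounded distance along such a cusp.

We start from the $\varepsilon$-regularity theorem of Cheeger and Tian \cite{CT}, and finish with the barycenter method of Besson, Courtois and Gallot \cite{BCG}. The weighted estimates in between follow Agmon's method \cite{Ag}, and the induction on successive minima is modeled on \cite{EMM}. For exactly static metrics with compact quotient, a related rigidity theorem is due to Bahuaud, Gunasekaran, Kunduri, Woolgar and Wylie \cite{BGKW,Wy}.

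\section{Short loops}

Until the end of Section \ref{sec:obs}, $(X,\g)$ is a closed Einstein $4$-manifold with $\Ric=-3\g$, and $\eu=\eu(X)$. The letters $c,C$ denote positive universal constants, and $C_\eu$ denotes constants depending only on $\eu$. We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ if also $b\lesssim a$. The $r$-neighborhood of a set $A$ is $N_r(A)$.

The Gauss--Bonnet formula gives $\vol(X)+\int|\Rm|^2\lesssim\eu$. By \cite[Theorem 0.8]{CT}, there is a universal $\varepsilon_0>0$ such that $\int_{B(x,1)}|\Rm|^2\leq\varepsilon_0$ implies $|\Rm|\leq C$ on $B(x,\frac12)$. No lower volume bound is needed for this. Let $S$ be the set of centers of a maximal disjoint family of unit balls on which the hypothesis fails. Then $\#S\lesssim\eu$. Put $X_R=X\setminus N_R(S)$. On $X_2$ the curvature is universally bounded, and by elliptic regularity so is each of its covariant derivatives.

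We recall the local description of such metrics; see \cite{BK,Fu}. Fix a small universal $r_0$. For $x\in X_2$, pull $\g$ back to the ball of radius $100r_0$ in $T_xX$, and let $D_x$ be the ball of radius $10r_0$. These metrics form a $C^\infty$-precompact family. A geodesic loop at $x$ of length less than $r_0$ determines a local isometry $\gamma$ with $\exp_x\circ\gamma=\exp_x$, which has no fixed points unless the loop is constant. Composition of these isometries is compatible with the product in $\pi_1(X,x)$. Set
\[
Z_\gamma(y)=\exp_y^{-1}(\gamma y),\qquad z_\gamma=(Z_\gamma,\nabla Z_\gamma)(x),\qquad \|\gamma\|=\|\gamma\|_x=|z_\gamma|.
\]
An isometry depends smoothly on its $1$-jet. So Taylor's formula gives, in every $C^j(D_x)$ and for loops of small norm,
\begin{equation}\label{taylor}
\begin{gathered}
Z_\gamma=O(\|\gamma\|),\quad \Lie_{Z_\gamma}\g=O(\|\gamma\|^2),\quad Z_{\gamma\gamma'}=Z_\gamma+Z_{\gamma'}+O(\|\gamma\|\|\gamma'\|),\\
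Z_{\gamma^n}=nZ_\gamma+O(n^2\|\gamma\|^2),\quad Z_{[\gamma,\gamma']}=\pm[Z_\gamma,Z_{\gamma'}]+O\big((\|\gamma\|+\|\gamma'\|)^3\big),
\end{gathered}
\end{equation}
as long as $|n|\|\gamma\|$ is small. If the loop has length $d$ and holonomy $R_\gamma$, then $\|\gamma\|\asymp d+|R_\gamma-1|$. A short loop can be slid along a unit speed path. Its holonomy then changes at a rate $\lesssim d$, and $\log\|\gamma\|$ changes at a bounded rate.

Fix a universal $r_1\ll r_0$. Let $\lambda_k(x)$ be the infimum of those $r\leq r_1$ for which there are $k$ loops of norm at most $r$ with $|z_{\gamma_1}\wedge\dots\wedge z_{\gamma_k}|\geq(r/4)^k$. If there is no such $r$, put $\lambda_k(x)=r_1$. Thus $\lambda_1$ is the least norm of a non-constant loop, truncated at $r_1$, and $\lambda_1\leq\lambda_k$.

For a function $F\geq0$, let $F^\av(x)$ be the Euclidean average of $F\circ\exp_x$ over $D_x$. The geodesic flow preserves the Liouville measure, so
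\begin{equation}\label{liouville}
\int_XF^\av=\int_XF.
\end{equation}
We will also use this, up to constant factors, with weights whose logarithms have bounded oscillation on unit balls.

Now take points $x_i\in(X^i)_2$ in a sequence of such manifolds $X^i$, and scales $s_i\to0$. Along a subsequence, the balls $D_{x_i}$ converge to an Einstein metric. By \eqref{taylor}, the sets $\{Z_\gamma/s_i\}$ converge to a closed subgroup $G$ of its vector space of Killing fields. We call $G$ a \emph{limit group}, and we norm Killing fields by their $1$-jets. By using a finite chain of balls, we can also continue $G$ along any sequence of paths of bounded length in $(X^i)_2$.

\begin{lem}\label{limits}
Along a further subsequence, the following hold.
\begin{itemize}
\item[(a)] $\lim\lambda_k(x_i)/s_i\asymp m_k$, where $m_k\in[0,\infty]$ is the $k$-th successive minimum of $G$.
\item[(b)] Suitable multiples of the counting measures on $\{Z_\gamma/s_i\}$ converge to a Haar measure on $G$.
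\item[(c)] The identity component $G^0$ is a nilpotent Lie algebra of dimension at most $3$. Any basis of a nilpotent Lie algebra of Killing fields is pointwise independent on a dense open set.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $t$ be the limit. If $0<t<\infty$, then $G$ has $k$ independent elements of norm at most $t$. If $t=0$, powers of the $k$ loops give $k$ independent lines in $G$. So $m_k\leq t$. Conversely, for $r>Cm_k$ the group $G$ is $r/100$-dense in some $k$-plane. It then contains $k$ almost orthogonal elements of norm about $r/2$, so $t\leq r$.

(b) Multiplication by a loop is injective, and by \eqref{taylor} it acts as a translation up to an error tending to zero. Normalize the measures to give the unit ball mass one. They are then locally bounded, and every limit is non-zero and $G$-invariant.

(c) Powers of commutators show that $[G,G]\subset G^0$. By \cite[\S3]{Fu}, the limit of the pseudogroups of short loops is a Lie group germ with nilpotent Lie algebra. This algebra contains $G$, so $G^0$ is nilpotent.

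Let $\mathfrak a$ be a nilpotent algebra of Killing fields, and let $y$ be a point near which the orbit dimension is constant. Suppose $K\in\mathfrak a$ vanishes at $y$. Then $\mathrm{ad}\,K$ is nilpotent, and skew for the jet norm at $y$, so $K$ is central. Hence $\nabla K$ vanishes on the tangent space of the orbit. By constancy of the orbit dimension, the image of $\nabla K$ lies in this space. Since $\nabla K$ is skew, it vanishes at $y$, and $K=0$.

Finally, if $\dim G^0\geq4$, there is an open orbit. A non-zero central $K$ has constant length on it. This contradicts Bochner's formula $\frac12\Delta|K|^2=|\nabla K|^2+3|K|^2$.
\end{proof}

\begin{lem}\label{basic}
\begin{itemize}
\item[(a)] $\lambda_4\geq c$, and each $\log\lambda_k$ has bounded oscillation on unit balls centered in $X_3$.
\item[(b)] $\int_{X_3\setminus X_R}\lambda_1^{-1}\leq C(R)\,\eu$ for every $R$.
\item[(c)] Let $\delta$ be a non-constant loop of least norm at $x$. If $\|\gamma\|<\lambda_2(x)$, then $\gamma=\delta^n$ with $|n|\lambda_1\leq3\|\gamma\|$.
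\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from Lemma \ref{limits}(a),(c) by contradiction. For (b), the powers of $\delta$ show that $D_x$ covers $B(x,r_0)$ at least $c/\lambda_1(x)$ times. So $\vol B(x,r_0)\lesssim\lambda_1(x)$. By Bishop--Gromov, $C(R)\,\eu$ such balls cover $X_3\setminus X_R$.

For (c), minimize $r=\|\gamma\delta^{-n}\|$ over $|n|\lambda_1\leq5\|\gamma\|$. The minimizer has $|n|\lambda_1\leq3\|\gamma\|$. Suppose $\gamma'=\gamma\delta^{-n}\neq1$. Then $r\geq\lambda_1$, and $\|\gamma'\delta^m\|\geq r$ whenever $|m|\lambda_1\leq2r$. By \eqref{taylor}, $z_{\gamma'}$ is at distance at least $0.8r$ from the line through $z_\delta$. Some power of $\delta$ has norm in $[r/3,r]$. Together with $\gamma'$ it shows that $\lambda_2\leq r\leq\|\gamma\|$, a contradiction.
\end{proof}

Call a unit speed geodesic $\sigma\colon[0,L]\to X_4$ \emph{taut} if it is a shortest path between its endpoints within its own unit neighborhood. The exact exponent in part (a) of the next lemma is essential. It is the rate at which a cusp of curvature $-3$ opens.

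\begin{lem}\label{growth}
\begin{itemize}
\item[(a)] Slide a loop $\gamma$ along a taut geodesic. If $e^{\sqrt3L}\|\gamma\|_{\sigma(0)}\leq c$, then $\|\gamma\|_{\sigma(L)}\lesssim e^{\sqrt3L}\|\gamma\|_{\sigma(0)}$.
\item[(b)] Let $G$ be a limit group which is a vector space with basis $K_1,\dots,K_k$, continued along a limit $\sigma$ of taut geodesics of length $L\geq2$. Then $v=|K_1\wedge\dots\wedge K_k|$ satisfies $v(\sigma(L))\lesssim e^{\sqrt{3k}\,L}\,v(\sigma(1))$.
\end{itemize}
\end{lem}

\begin{proof}
For $0\leq s<t<L$, let $A=A_s(t)$ be the symmetric operator with $J'=AJ$ for the normal Jacobi fields vanishing at $s$, and with $A\sigma'=0$. It satisfies
\begin{equation}\label{riccati}
(\tr A)'+|A|^2=3.
\end{equation}
As there are no conjugate points, Riccati comparison gives $|A|\leq C$ on $[s+1,L-1]$. For $t$ in this range, the Jacobi field with $J(s)=0$ and $J(t)=\xi$ is therefore at most $e^{C(t-s)}|\xi|$ in $C^1$. For $|\xi|\leq e^{-C(t-s)}$, the curve $\exp J$ has length at most
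\[
t-s+\langle\sigma',\xi\rangle+\tfrac12A(\xi,\xi)+e^{C(t-s)}|\xi|^3 .
\]
Let a geodesic loop at $\sigma(t)$, parametrized on $[0,1]$, have length $d$ and end velocities $\xi_0,\xi_1$. For both $\xi=\xi_0$ and $\xi=-\xi_1$ the curve $\exp J$ ends at $\sigma(t)$, so its length is at least $t-s$. Adding the two inequalities gives
\begin{equation}\label{barrier}
\tfrac12(d^2)'=\langle\sigma',\xi_1-\xi_0\rangle\leq\tfrac12A(\xi_0,\xi_0)+\tfrac12A(\xi_1,\xi_1)+e^{C(t-s)}d^3 .
\end{equation}
After increasing $C$, this is trivially true for larger $d$ as well. The same argument with a linear variation on $[t-1,t]$ gives $(\log d)'\leq C$ on $[1,L]$.

In the situation of (b), these inequalities become $\langle\nabla_{\sigma'}K,K\rangle\leq A_0(K,K)$ on $[1,L-1]$ and $\langle\nabla_{\sigma'}K,K\rangle\leq C|K|^2$ on $[1,L]$, for all $K\in G$. Where $v>0$, we get $(\log v)'\leq\sqrt k\,|A_0|$ and $(\log v)'\leq C$ respectively. By \eqref{riccati} and Cauchy--Schwarz, $\int_1^{L-1}|A_0|\leq\sqrt3L+C$. This proves (b).

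For (a), let $\alpha$ be the largest eigenvalue of $A$, and put $\beta^2=|A|^2-2\sqrt3\,\alpha+3$ with $\beta\geq 0$. Then $|\tr A-\sqrt3|\leq2\beta$. If $\phi$ is supported in $[s+1,L-1]$, then \eqref{riccati} gives
\begin{equation}\label{window}
2\sqrt3\int\phi^2(\alpha-\sqrt3)=\int\big(2\phi\phi'(\tr A-\sqrt3)-\phi^2\beta^2\big)\leq4\int\phi'^2 .
\end{equation}
Put $a(t)=-\log\|\gamma\|_{\sigma(0)}-\sqrt3\,t$, which is large on $[0,L]$, and $\theta(t)=\int_0^ta^{-2/3}$. Given $4\leq\tau\leq L$, let $\eta$ be the piecewise linear function which is $1$ on $[2,\tau-2]$ and $0$ off $[1,\tau-1]$. Let $\phi_j=\eta\cos(\theta-j\pi/2)$ where $|\theta-j\pi/2|\leq\pi/2$, and $\phi_j=0$ elsewhere. Then $\sum\phi_j^2=\eta^2$ and $\sum\int\phi_j'^2\leq C$, and the supports have length $\lesssim a^{2/3}$. Apply \eqref{barrier} and \eqref{window} to each $\phi_j$, with $s$ one unit before its support, and sum:
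\[
\int\eta^2\big((\log d)'-\sqrt3\big)\leq C+\int_0^\tau e^{Ca^{2/3}}d .
\]
Now $\int\eta^2(\log d)'$ is a mean of $\log d$ over $[\tau-2,\tau-1]$ minus a mean over $[1,2]$. Since $(\log d)'\leq C$, we obtain
\[
\log d(\tau)\leq-a(\tau)+C+\int_0^\tau e^{Ca^{2/3}}d .
\]
This also holds for $\tau\leq4$. If $a(L)$ is large enough, a continuity argument keeps the last integral below $1$. Hence $d\lesssim e^{-a}$ on $[0,L]$. Integrating, the holonomy changes by $\lesssim e^{-a(L)}$, which proves (a).
\end{proof}

\section{Two estimates}

Where $X$ collapses along circles, $\lambda_1^{-1}d\vol$ is comparable to the volume of the $3$-dimensional quotient. Its total mass is not bounded in terms of $\eu$, as a product of hyperbolic surfaces with a short geodesic shows. In this section we prove that such product necks are the only cause.

\begin{prop}\label{higher}
$\int_{X_3}\lambda_2^{-1}\lesssim\eu$.
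\end{prop}

\begin{proof}
Put $I_k=\int_{X_3}\lambda_k^{-1}$. By Lemma \ref{basic}(a), $I_4\lesssim\eu$. So it is enough to show that $I_k\lesssim\eu+I_{k+1}$ for $k=2,3$. For vector fields $K_i$, define
\begin{align*}
\Theta(K_1,K_2)&=|K_1\wedge K_2|^2,\\
\Theta(K_1,K_2,K_3)&=|K_1\wedge K_2\wedge K_3|^2+\tfrac14\Big(\sum_{\rm cyclic}\langle[K_1,K_2],K_3\rangle\Big)^2 .
\end{align*}
A constant linear substitution multiplies $\Theta$ by the square of its determinant.

\emph{Step 1.} Let $K_1,\dots,K_k$ be a basis of a nilpotent algebra of Killing fields, and let $v=|K_1\wedge\dots\wedge K_k|$. We claim that, where $v>0$,
\begin{equation}\label{subharm}
\Delta\log\Theta\geq12\quad(k=2),\qquad\Delta\log\Theta\geq16\quad(k=3).
\end{equation}
Suppose the fields commute, and take them orthonormal at the given point. Bochner's formula gives
\[
\Delta\log v=3k+\sum_i|\nabla K_i|^2-2\sum_{i,j}|\nabla_{K_j}K_i|^2\geq3k,
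\]
because $\nabla K_i$ is skew and $\nabla_{K_j}K_i$ is normal to the orbit. Otherwise $k=3$, and we may assume that $[K_1,K_2]=K_3$ is central. Put $b=|K_3|^4/4v^2$. The orbits are hypersurfaces of scalar curvature $-2b$, so the Riccati and Gauss equations give $\Delta\log v=9-2b$. Bochner's formula gives $\Delta\log|K_3|\geq3+2b$. Since $\Theta=v^2+|K_3|^4/4$, convexity yields
\[
\tfrac12\Delta\log\Theta\geq\frac{(9-2b)+2b(3+2b)}{1+b}=8+\frac{(2b-1)^2}{1+b}.
\]
This proves \eqref{subharm}. Put $L_2=2.5>\sqrt6$ and $L_3=3.05>3$. Completing the square, and using continuity where $v=0$, we get everywhere
\begin{equation}\label{drift}
\Delta\Theta-\langle\zeta,\nabla\Theta\rangle\geq\tfrac12\Theta\qquad\text{for all vectors }\zeta\text{ with }|\zeta|\leq2L_k+1.75 .
\end{equation}
The pairs consisting of a limit metric and such an algebra form a compact family. So Lemma \ref{limits}(c) also gives $\Theta+|\nabla\Theta|\lesssim(v^2)^\av\asymp\Theta^\av$, with both averages comparable to the Gram determinant of the $1$-jets of the $K_i$.

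\emph{Step 2.} We transfer $\Theta$ to $X$. Smoothing in tangent balls gives a function $s\asymp\sqrt{\lambda_k\lambda_{k+1}}$ on $X_4$ such that each derivative of $\log s$ is bounded. Fix a smooth $\kappa\geq0$, supported in $[-1,1]$ and positive at $0$. Put $m_\gamma(x)=\kappa(\|\gamma\|_x^2/s(x)^2)$ and
\[
u=\Big(\sum_\gamma m_\gamma\Big)^{-k-2}\sum_{\gamma_1,\dots,\gamma_k}m_{\gamma_1}\cdots m_{\gamma_k}\,\Theta(Z_{\gamma_1},\dots,Z_{\gamma_k}).
\]
Consider points $x_i$ with $\lambda_{k+1}/\lambda_k\to\infty$, and the scales $s(x_i)$. By Lemma \ref{limits}, the limit group is a $k$-dimensional nilpotent algebra, and the normalized sums converge smoothly to Lebesgue integrals over it. Let $\varrho(y)$ be the volume of the limit of the ellipsoids $\{\|K\|_y\leq s(y)/s(x_i)\}$. The first sum tends to a constant times $\varrho$, and the second to a constant times $\varrho^{k+2}\Theta(K_1,\dots,K_k)$. So constant multiples of $u$ converge smoothly to $\Theta(K_1,\dots,K_k)$.

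Given large $R$ and $\Lambda$, let $\Omega=\{x\in X_{3R}:\lambda_{k+1}\geq\Lambda\lambda_k\}$. By the preceding paragraph, for any $R$ and $\varepsilon>0$ we can choose $\Lambda$ so that the following hold on $N_{R+2}(\Omega)$. First, $u+|\nabla u|\lesssim u^\av$, and $u$ satisfies \eqref{drift} up to an error $\varepsilon u^\av$. Second, whenever $d(x,y)\leq R$,
\[
\tfrac12\Big|\log\frac{u^\av(x)}{u^\av(y)}\Big|\leq\sqrt{3k}\,d(x,y)+C,\qquad\Big|\log\frac{\lambda_k(x)}{\lambda_k(y)}\Big|\leq\sqrt3\,d(x,y)+C,
\]
where $C$ is independent of $R$. For the first inequality, apply Lemma \ref{growth}(b) to a shortest geodesic from $y$ to a point near $x$ where $v^2\gtrsim\Theta^\av$. For the second, apply Lemmas \ref{growth}(a) and \ref{limits}(a) at the scale $\lambda_k(y)$.

\emph{Step 3.} On $N_2(\Omega)$ define
\[
\varphi(x)=\inf_y\big(\tfrac12\log u^\av(y)+L_k\,d(x,y)\big),\qquad\omega(x)=\inf_y\big(\log\lambda_k(y)+1.75\,d(x,y)\big),
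\]
where $y$ ranges over $B(x,R)$. For a large universal $R$, only points of $B(x,R/2)$ matter. So $|\nabla\varphi|\leq L_k$ and $|\nabla\omega|\leq1.75$, while $e^{2\varphi}\asymp u^\av$ and $e^\omega\asymp\lambda_k$. The field $W=e^{-\omega-2\varphi}\nabla u$ therefore satisfies
\[
|W|\lesssim\lambda_k^{-1},\qquad\dv W\geq\big(c\,u/u^\av-C\varepsilon\big)\lambda_k^{-1}.
\]
Integrate against a $1$-Lipschitz cutoff which is $1$ on $N_1(\Omega)$ and $0$ off $N_2(\Omega)$. We have $(u/u^\av)^\av\gtrsim1$ on $\Omega$. So for a small universal $\varepsilon$, \eqref{liouville} gives
\[
\int_\Omega\lambda_k^{-1}\lesssim\int_{X_3\setminus\Omega}\lambda_k^{-1}\leq C(3R)\,\eu+\Lambda I_{k+1}.\qedhere
\]
\end{proof}

From now on, $\lambda=\lambda_1$ and $\Omega=\{x\in X_{12}:\lambda_2\geq\Lambda\lambda\}$ for a large universal $\Lambda$. By Proposition \ref{higher} and Lemma \ref{basic}(b),
\begin{equation}\label{offOmega}
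\int_{X_3\setminus\Omega}\lambda^{-1}\lesssim\eu.
\end{equation}
On $N_5(\Omega)$, the loop $\delta$ of least norm is unique up to inversion, by Lemma \ref{basic}(c). Its length $V=|Z_\delta|\leq\lambda$ is thus a smooth positive function. Put $Z=Z_\delta$. Let $\Xi$ be the skew part of $\nabla Z$, restricted as a $2$-form to $Z^\perp$.

Where $V\asymp\lambda$, we also use the following quantities:
\[
Y=\nabla\log V,\quad w=|Y|^2-3,\quad T=\nabla Y|_{Z^\perp},\quad B=*\Xi/V,\quad p=\langle Y,B\rangle.
\]
Here $*$ is the Hodge star of $Z^\perp$. In defining $T$ and $B$ we replace $Z$ by $\frac12(Z_\delta-Z_{\delta^{-1}})$. This changes them by $O(\lambda)$ and makes them independent of the choice of $\delta$. The function
\[
E=|w|+|B|+|T|+\lambda
\]
measures the distance from the product of a hyperbolic surface and a thin cusp.

\begin{prop}\label{rankone}
There is a set $P\subset\Omega$ such that, for every $x\in P$, we have $V\asymp\lambda$ and $|w|\leq1$ on $D_x$, and $E\lesssim E^\av(x)$ on $\frac12D_x$. Moreover,
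\[
\int_{X_3\setminus P}\frac1\lambda+\int_P\frac{E^\av}{\lambda}\leq C_\eu .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a Lipschitz weight.} Let $X^\circ$ be the union of the closed unit balls around a maximal $1$-separated subset of $X_5$, and let $d^\circ$ be its path distance. At most $C\eu$ of these balls meet $X\setminus X_7$, and a shortest path visits each of them within a time interval of length $2$. After removing these intervals, the path consists of at most $C\eu$ taut geodesics. So Lemma \ref{growth}(a) gives $\lambda(x)\leq C_\eu\,e^{\sqrt3\,d^\circ(x,y)}\lambda(y)$; this is trivial when the right side exceeds $r_1$. Consequently,
\[
\varphi(x)=\inf_{y\in X^\circ}\big(\log\lambda(y)+\sqrt3\,d^\circ(x,y)\big)
\]
satisfies $|\nabla\varphi|\leq\sqrt3$ and $\log\lambda-C_\eu\leq\varphi\leq\log\lambda$.

\emph{Step 2: most points look like products.} By \eqref{taylor}, $\Delta Z=3Z+O(\lambda^2)$ and $|\nabla Z|^2=2|\nabla V|^2+|\Xi|^2+O(\lambda^3)$. Hence
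\[
V\Delta V=|\nabla V|^2+3V^2+|\Xi|^2+O(\lambda^3).
\]
Put $q=\lambda^{-2}\big((|\nabla V|-\sqrt3\,V)^2+|\Xi|^2\big)$. Since $|\nabla\varphi|\leq\sqrt3$,
\[
\dv(e^{-2\varphi}\nabla V)\geq\frac{e^{-2\varphi}}V(\lambda^2q-C\lambda^3)\geq\frac q\lambda-C_\eu\frac\lambda V .
\]
Wherever $V\ll\lambda$, the almost skew map $\nabla Z$ has two singular values $\asymp\lambda$. As $1/|z|$ is locally integrable in the plane, this gives $(\lambda/V)^\av\lesssim1$. Now integrate against a cutoff which is $1$ on $N_1(\Omega)$ and $0$ off $N_2(\Omega)$. Using $|\nabla V|\lesssim\lambda$, \eqref{liouville} and \eqref{offOmega}, we obtain $\int_\Omega q^\av/\lambda\leq C_\eu$.

Let $P=\{x\in\Omega:q^\av\leq\varepsilon_1\}$ for a small universal $\varepsilon_1$. Then
\begin{equation}\label{offP}
\int_{X_3\setminus P}\lambda^{-1}\leq C_\eu .
\end{equation}
We have $\lambda^2\lesssim V^2+\lambda^2q$, so $V\asymp\lambda$ wherever $q$ is small. For $x\in P$, the bound $|\nabla V|\lesssim\lambda$ extends this to all of $D_x$. Each derivative of $w$, $B$ and $T$ is then bounded on $D_x$. By interpolation, $w$ and $B$ are as small as we wish in $C^3(D_x)$ when $\varepsilon_1$ and $1/\Lambda$ are small.

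\emph{Step 3: the reduced equations.} Let $x\in P$. Near any point of $D_x$, transport $\g$ from a transversal by the flow of $Z/\lambda(x)$. This gives an exactly invariant metric, which is $O(\lambda)$-close to $\g$ in every $C^j$. On its $3$-dimensional local quotient $\check\g$, O'Neill's formulas \cite[Chapter 9]{Besse} turn the Einstein condition into
\begin{equation}\label{KK}
\begin{gathered}
\dv Y=-w+2|B|^2,\qquad dB=-2Y\wedge B,\qquad\dv B=p,\\
\Ric_{\check\g}=T+Y\otimes Y-3\check\g+2(|B|^2\check\g-B\otimes B).
\end{gathered}
\end{equation}
These equations, and those derived from them below, hold up to $O(\lambda)$ in every $C^j$. On invariant functions, the Laplacian of $X$ is $\Delta=\check\Delta+Y$. Bochner's formula for the gradient field $Y$ gives
\begin{equation}\label{bochner}
\Delta w=2|T|^2+2(3+w)w+O(|B|^2+|B||\nabla B|+\lambda).
\end{equation}
So $T$ is small as well. We may thus assume $E\leq\varepsilon$ on $D_x$, for a small universal $\varepsilon$ of our choice.

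In dimension three, $\Ric$ determines $\Rm$. Therefore \eqref{KK} shows that $\Rm_{\check\g}(\cdot,\cdot)Y$ is linear in $(w,B,T)$, with smooth bounded coefficients. The curl of $T$ is $\Rm_{\check\g}(\cdot,\cdot)Y$, its divergence is $\nabla\dv Y+\Ric_{\check\g}(Y)$, and $\nabla w=2T(Y)$. Interior elliptic estimates, first for $B$ and then for $(w,T)$, give
\[
\|(w,B,T)\|_{C^3(\frac12D_x)}\lesssim E^\av(x).
\]
In particular, all terms which are quadratic in $(w,B,T)$ and their first two derivatives are $O(Q)$ in $C^1(\frac12D_x)$, where $Q=\varepsilon E^\av(x)+\lambda(x)$. We claim that
\begin{equation}\label{linear}
\begin{aligned}
\Delta w&=6w+O(Q),&\nabla_YB+6B&=O(|p|+|\nabla p|+Q),\\
\Delta p&=6p+O(Q),&\nabla_YT+3T&=O(|w|+|\nabla w|+|\nabla^2w|+Q).
\end{aligned}
\end{equation}
The equation for $w$ is \eqref{bochner}. The Weitzenb\"ock formula and \eqref{KK} give
\[
\check\Delta B=\nabla p-2\nabla_YB+2pY+\Ric_{\check\g}(B)+O(Q).
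\]
Pairing with $Y$ gives $\check\Delta p=-Yp+6p+O(Q)$, the equation for $p$. The equation for $B$ follows from $\nabla_YB=\iota_YdB+\nabla p-T(B)$. Finally,
\[
\nabla_YT=\tfrac12\nabla^2w-T^2-\Rm_{\check\g}(\cdot,Y)Y .
\]
For $\nu=Y/|Y|$ and a unit vector $\xi\perp\nu$, \eqref{KK} shows that the sectional curvature of $\xi\wedge\nu$ is $T(\xi,\xi)+T(\nu,\nu)+w+O(Q)$. Since $T(Y)=\frac12\nabla w$, this proves the equation for $T$.

\emph{Step 4: integration.} Write $I(F)=\int_PF/V$. Let $\chi$ be a cutoff with bounded derivatives, equal to $1$ on $N_{r_0}(P)$ and supported in $N_{5r_0}(P)$. On its support, the divergence in $X$ satisfies $\dv(Y/V)=-\Delta(1/V)=O(\varepsilon)/V$, by \eqref{KK}. By \eqref{offP}, every bounded term supported off $P$ contributes at most $C_\eu$ to an integral with weight $1/V$. In particular $I(E^\av)\lesssim I(E)+C_\eu$ by \eqref{liouville}, and likewise for $|w|$ and $|p|$.

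Integrate Kato's inequality $\Delta|w|\geq6|w|-CQ$, and the same inequality for $p$, against $\chi/V$. This gives
\[
I(|w|+|p|)\lesssim\varepsilon I(E)+C_\eu .
\]
By Schauder estimates, the right sides in the second column of \eqref{linear} are $\lesssim|w|^\av+|p|^\av+Q$. They bound $Y|B|+6|B|$ and $Y|T|+3|T|$ from above. Integrating against $\chi/V$ once more gives
\[
I(|B|+|T|)\lesssim I(|w|+|p|)+\varepsilon I(E)+C_\eu .
\]
Also $I(\lambda)\lesssim\vol(X)$. Thus $I(E)\leq C\varepsilon I(E)+C_\eu$. Since $I(E)$ is finite, a small $\varepsilon$ gives $I(E)\leq C_\eu$, and so $I(E^\av)\leq C_\eu$.
\end{proof}

\section{The obstruction}\label{sec:obs}

\begin{proof}[Proof of Theorem \ref{obstruction}]
If the Einstein constant were non-negative, $\pi_1(X)$ would be virtually abelian by the Cheeger--Gromoll theorem. Its image in $\pi_1(M)$ would be cyclic, and $f$ would vanish on $H_3$. So we may rescale to $\Ric=-3\g$.

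Call a loop in $X$ \emph{admissible} if it is non-zero in $H_1(X;\Q)$ and its image in $M$ is contractible. Let $\ell(x)$ be the least length of an admissible loop at $x$. Let $\Phi$ be any smooth map homotopic to $f$. Its regular fibers are Poincar\'e dual to the pull-back of the fundamental class of $M$, which is non-zero. So each regular fiber has an admissible component, and the integral of $1/\ell$ along this component is at least $1$. The coarea formula gives
\begin{equation}\label{coarea}
\vol(M)\leq\int_X\frac{J\Phi}{\ell},
\end{equation}
where $J\Phi$ is the product of the three singular values of $d\Phi$. We will construct $\Phi$ so that the right side is at most $C_\eu$.

\emph{Step 1: the map.} Lift $f$ to an equivariant map $\tilde f\colon\tilde X\to\Hy^3$. Let $P'$ be the open $r_0$-neighborhood of $P$. Since $|Y|^2\geq2$ on $P'$, every flow line of $Y=\nabla\log V$ leaves $P'$ in bounded time. Let $\pi\colon\tilde X\to\tilde X$ move each point over $P'$ to its first forward exit point, and fix all other points. Let $\nu_y$ be the visual probability measure on $\partial\Hy^3$ seen from $\tilde f(\pi y)$. The family $\nu_y$ is measurable and equivariant, and it is constant along flow lines over $P'$.

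Fix a small universal $r_2\leq r_0$. Let $\rho\geq0$ be a smooth function which is $1$ near $0$ and vanishes beyond $r_2$. Over $X_3$, define
\[
\mu'_x=\int_{D_x}\rho(d(x,y))^4\,\nu_{\exp_xy}\,d\vol(y).
\]
To deal with the rest of $X$, choose a smooth invariant function $\rho_1\colon\tilde X\times\tilde X\to[0,1]$ with $|\nabla\rho_1|\leq C$, equal to $1$ when $d(x,y)\leq1$ and to $0$ when $d(x,y)\geq2$. Let $\mu''_x$ be the probability measure proportional to $\int\rho_1(x,y)^2\nu_y\,d\vol(y)$. Put $\mu=\chi_1^2\mu'+\chi_2^2\mu''$. Here $\chi_1,\chi_2$ are smooth with bounded gradients, $\chi_1^2+\chi_2^2=1$, and $\chi_1$ is $1$ on $X_5$ and $0$ off $X_4$.

The measures $\mu_x$ have mass $|\mu_x|\asymp1$, full support and no atoms. For a continuous function $\vartheta$ on $\partial\Hy^3$, write
\[
F(x)=\int\vartheta\,d\mu_x,\qquad|\vartheta|_x^2=\int\vartheta^2d\mu_x .
\]
Cauchy--Schwarz and Bishop--Gromov give $|dF_x|\lesssim|\vartheta|_x$ everywhere.

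Let $b_\xi$ denote the Busemann functions of $\Hy^3$. Following \cite{BCG}, define $\Phi(x)$ as the unique point at which $\int db_\xi\,d\mu_x(\xi)=0$. This is a smooth equivariant map, so it descends to a map homotopic to $f$. At $\Phi(x)$, the form $N=|\mu_x|^{-1}\int db_\xi\otimes db_\xi\,d\mu_x$ is positive and has trace one. Since $\nabla db_\xi=1-db_\xi\otimes db_\xi$, differentiation gives
\[
|\mu_x|\,\langle(1-N)d\Phi(u),u'\rangle=-dF_x(u),\qquad\text{where }\vartheta(\xi)=db_\xi(u').
\]
So a bound $|dF_x(u)|\leq t|\vartheta|_x$ for all $\vartheta$ implies $|N^{-1/2}(1-N)d\Phi(u)|\lesssim t$. If $n_1\geq n_2\geq n_3$ are the eigenvalues of $N$, then
\[
\det(1-N)=(n_1+n_2)(n_1+n_3)(n_2+n_3)\gtrsim\sqrt{\det N}.
\]
It follows that $J\Phi\lesssim1$ everywhere, and that
\begin{equation}\label{plane}
\begin{gathered}
\text{if $|dF_x(u)|\leq t|u||\vartheta|_x$ for all $\vartheta$ and all $u$ in some $2$-plane,}\\
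\text{then $J\Phi(x)\lesssim t$.}
\end{gathered}
\end{equation}

Admissible loops have infinite order. Bishop's inequality in $\tilde X$ therefore gives $\vol B(x,2)\lesssim\ell(x)$, so the integral of $1/\ell$ over any unit ball is bounded. Hence $X\setminus X_6$ contributes $\lesssim\eu$ to \eqref{coarea}. So does the set where $\ell\geq c$, for any fixed $c$.

\emph{Step 2: loops with rotation.} Let $x\in X_6$, with $\ell(x)$ small. Since $SO(4)$ is compact, a bounded power $\gamma$ of a shortest admissible loop has $\|\gamma\|<r_1$. It is admissible, and its length is $d\asymp\ell(x)$. We claim that
\begin{equation}\label{rotation}
J\Phi(x)/\ell(x)\lesssim1/\|\gamma\| .
\end{equation}
Work in $D_x$, and put $H(y)=\int\vartheta\,d\nu_{\exp_xy}$ and $\rho_z(y)=\rho(d(z,y))$. Then $F(z)=\int\rho_z^4H$, and $\int\rho_x^4H^2\leq|\vartheta|_x^2$. Since $\gamma$ is trivial in $\pi_1(M)$, both $H$ and $F$ are $\gamma$-invariant. After parallel transport, the $z$-gradients of $\rho_z^4$ at $x$ and at $\gamma x$ differ by $\lesssim d\,(\rho_x+\rho_{\gamma x})^2$. Also $\int\rho_{\gamma x}^4H^2=\int\rho_x^4H^2$. Therefore
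\[
|dF_x\circ(R_\gamma-1)|\lesssim d\,|\vartheta|_x .
\]
If $d\ll\|\gamma\|$, then $R_\gamma-1$ has two singular values $\asymp\|\gamma\|$, and \eqref{plane} gives $J\Phi\lesssim d/\|\gamma\|$. Otherwise the same bound follows from $J\Phi\lesssim1$. This proves \eqref{rotation}.

By Propositions \ref{higher} and \ref{rankone}, the points with $\|\gamma\|\geq\lambda_2$ or with $x\notin P$ now contribute at most $C_\eu$ to \eqref{coarea}.

\emph{Step 3: product necks.} It remains to treat $x\in P$ with $\|\gamma\|<\lambda_2(x)$. By Lemma \ref{basic}(c), $\gamma=\delta^n$. As $\pi_1(M)$ is torsion-free, $\delta$ is trivial in $\pi_1(M)$, so $H\circ\delta=H$. Since $V\asymp\lambda$, \eqref{taylor} gives $\ell(x)\gtrsim\lambda(x)$. By Proposition \ref{rankone}, it suffices to show that $J\Phi(x)\lesssim E^\av(x)$.

Let $K=Z/\lambda(x)$. Since $r_2$ is small, the support of $\rho_x$ lies in a flow box of $K$. There, the invariant metric from the proof of Proposition \ref{rankone} has the form $\check\g+|K|^2(d\theta+a)^2$, where $K=\partial_\theta$ and $|da|\lesssim|B|+\lambda$. Choose $\theta$ so that $\theta(x)=0$ and $|a|\lesssim E^\av(x)$. Up to $O(E^\av(x))$, we then have $\Lie_Y\g=6|K|^2d\theta^2$ and $\Lie_{\theta K}\g=2|K|^2d\theta^2$. So both fields
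\[
U=K\qquad\text{and}\qquad U=Y-3\theta K
\]
satisfy $|\Lie_U\g|\lesssim E^\av(x)$. Moving $x$ and $y$ together along $U$ changes the density $\rho_x^4\,d\vol$ at a rate $\lesssim E^\av(x)\rho_x^3$. Hence
\[
dF_x(U)=-\int H\dv(\rho_x^4\,U)+O\big(E^\av(x)|\vartheta|_x\big).
\]
The term with $Y$ vanishes, because $H$ is constant along its flow lines. For the terms with $K$, let $\phi$ be $\rho_x^4$ or $\theta\rho_x^4$. Then $\int H(\phi\circ\delta-\phi)=0$, and by \eqref{taylor},
\[
|\phi\circ\delta-\phi-\dv(\phi Z)|\lesssim\lambda^2(\rho_x+\rho_x\circ\delta)^2 .
\]
Thus $|\int H\dv(\phi K)|\lesssim\lambda|\vartheta|_x$. We conclude that $|dF_x(K)|+|dF_x(Y)|\lesssim E^\av(x)|\vartheta|_x$. The vectors $K$ and $Y$ are almost orthogonal and have length $\asymp1$, so \eqref{plane} completes the proof.
\end{proof}

\section{Constructions}

We now use the elementary bundles and the vertical stabilization of \cite{Bay}, with the powers of a Dehn twist replaced by the powers of a pseudo-Anosov map.

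\begin{example}[Pseudo-Anosov blocks]\label{blocks}
Let $g,h\geq2$. Choose a pseudo-Anosov mapping class of $\Sigma_g$ which acts trivially on homology \cite{Th1}, and represent it by a diffeomorphism $\psi$ which fixes a disk pointwise. The mapping torus $M_m$ of $\psi^m$ is hyperbolic \cite{Th2}, and $\vol(M_m)=m\vol(M_1)$.

Let $Q_m=Q_m(g,h)$ be the pull-back of $M_m\to S^1$ under a map $\Sigma_h\to S^1$ dual to a non-separating curve. Its monodromy factorization has the single non-trivial factor $[\psi^m,1]$. The fixed disk gives a section of square zero. The signature vanishes, since the monodromy factors through $\mathbb Z$. The section and the trivial action on homology make the Serre spectral sequence degenerate, so $Q_m$ has the homology groups of $\Sigma_g\times\Sigma_h$.

The part of $Q_m$ over a dual curve maps to $M_m$ with degree $\pm1$. So the projection $Q_m\to M_m$ is non-zero on $H_3$.
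\end{example}

\begin{thm}\label{stabilize}
Let $W$ be a surface bundle or a Lefschetz fibration over $\Sigma_h$ with a section of square zero, and let $W_m$ be its section sum with $Q_m(g,h)$. For all large $m$, neither $Q_m$ nor $W_m$ is homotopy equivalent to an Einstein manifold. Each of the two sequences contains infinitely many homotopy types, and $W_m$ has the same signature as $W$.
\end{thm}

\begin{proof}
Collapsing the $W$ side fiberwise gives a degree one map $W_m\to Q_m$, which is onto on homology. So $W_m$, like $Q_m$, maps to $M_m$ non-trivially on $H_3$. The Euler characteristics do not depend on $m$, while $\vol(M_m)\to\infty$. Theorem \ref{obstruction} now gives the first claim.

If a fixed closed manifold maps to $M_m$ non-trivially on $H_3$, then the simplicial volume of $M_m$ is at most the largest Gromov norm in a generating set of its integral $H_3$. So each homotopy type occurs for only finitely many $m$. The signature is given by Novikov additivity.
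\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (i), take the bundles $Q_m(g,h)$. For (ii), let $W$ be one of the genus $3$ bundles over $\Sigma_h$, $h\geq9$, from \cite{EKKOS}. These have non-zero signature and a section of square zero. For (iii), a non-separating Dehn twist on the genus $3$ surface with one boundary component is a product of two commutators \cite{KO}. For each $h\geq2$, this gives a genus $3$ Lefschetz fibration $W$ over $\Sigma_h$ with one irreducible singular fiber and a section of square zero. In both cases, apply Theorem \ref{stabilize} with the blocks $Q_m(g-2,h)$.
\end{proof}

\begin{rk}\label{almost}
Every $Q_m$ is almost Einstein. Give $\Sigma_h$ a hyperbolic metric in which the chosen curve has a very long collar. Away from the collar, take the product with a hyperbolic metric on the fiber. Across the collar, let the fiber metric move slowly, through hyperbolic metrics, to its pull-back under $\psi^m$. As the collar lengthens, these metrics approach $\Hy^2\times\Hy^2$ uniformly in local covers, and their volumes tend to that of $\Sigma_g\times\Sigma_h$. Hence no inequality which persists under such approximation can rule out an Einstein metric on $Q_m$. What rules it out is the term $3T$ in \eqref{linear}, which damps the motion of the fiber along the neck.
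\end{rk}

\begin{rk}
The bound in Theorem \ref{obstruction} comes from compactness arguments, so we do not know how large $m$ must be. Our construction does not give examples with non-zero signature in fiber genus $3$ or $4$. It also does not decide whether the Dehn twist families of \cite{Bay} admit Einstein metrics.
\end{rk}

\end{document}
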